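\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\abs}{\lvert\cdot\rvert}
\newcommand{\p}{\underline{p}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\FZ}{\mathfrak{Z}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
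\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral decomposition and Arthur type]{On the spectral decomposition of representations of Arthur type of $p$-adic $\Sp_{2n}$ and $\SO_{2n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_n$ denote $\Sp_{2n}(F)$ or split $\SO_{2n+1}(F)$, where $F$ is a $p$-adic field. We prove that only representations of Arthur type occur in the spectral decomposition of a tensor product of representations of Arthur type, of their restriction from $G_n$ to $G_m$, and of their unitary induction from $G_m$ to $G_n$. In each case we compute the Arthur $\SL_2$ of the result. We also prove that $L^2(H\backslash G_n)$ is supported on representations of Arthur type for every reductive subgroup $H$. These statements were predicted by Burger--Li--Sarnak, Clozel and Sakellaridis--Venkatesh on the basis of the generalized Ramanujan conjecture, which we do not assume.
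\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Harmonic analysis on a locally compact group has two basic tasks: to find the irreducible unitary representations, and to decide which of them are needed to decompose the unitary representations that arise naturally. For $p$-adic general linear groups, the first task was carried out by Tadi\'c (\cite{Tad86}). Concerning the second, Venkatesh (\cite{Ven05}) showed that tensor products, restriction to Levi subgroups and induction from Levi subgroups never lead out of the representations of Arthur type, and he determined their effect on the Arthur $\SL_2$.

Let $F$ be a $p$-adic field, and let $G_n$ be $\Sp_{2n}(F)$ or split $\SO_{2n+1}(F)$. For these groups, recent work on the first task locates the representations of Arthur type inside the unitary dual; see \cite{HJLLZ24}. Atobe and M\'inguez (\cite{AM25}) showed that they exhaust the unitary representations of good parity. Lo (\cite{Lo26}) showed the same in purely bad parity, apart from one family $\abs^{1/2}\rtimes\pi'$ on $\Sp_{2n}(F)$. The present paper concerns the second task. We show that the rest of the unitary dual, including Lo's family and all complementary series, plays no part in the basic decomposition problems.

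This is a prediction of the global theory. Burger, Li and Sarnak (\cite{BLS92,BS91}; see \cite{CU04} for finite places) proved that the automorphic dual is stable under induction, restriction and tensor products. The generalized Ramanujan conjecture, in Arthur's form, says that the automorphic dual consists of representations of Arthur type. This led Clozel (\cite{Clo04,Clo07}) to conjecture that the three operations preserve Arthur type and induce well-defined maps on the Arthur $\SL_2$; see also \cite{Ven05,GGP20}. For a spherical variety $X$, the assertion that $L^2(X)$ is supported on representations of Arthur type with a single Arthur $\SL_2$ is part of the conjecture of Sakellaridis and Venkatesh, who deduce it from Arthur's conjectures in \cite[\S16]{SV17}. For classical groups we know of unconditional results only in special cases, such as the unramified spectrum in \cite{LR09} and the varieties treated by theta correspondence in \cite{GG14}.

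Let $N=N_n$ be $2n+1$ if $G_n=\Sp_{2n}(F)$, and $2n$ if $G_n=\SO_{2n+1}(F)$. The \emph{support} $\supp(\mathcal U)$ of a unitary representation $\mathcal U$ is the set of irreducible unitary representations weakly contained in it.

\begin{defn}\label{def:partition}
For an Arthur parameter $\psi$ of $G_n$, let $\p(\psi)$ be the partition of $N_n$ given by the restriction of $\psi$ to the Arthur $\SL_2(\BC)$. Let $\Pi_{\p}(G_n)$ be the union of the Arthur packets $\Pi_\psi$ with $\p(\psi)=\p$. For a family of integers $(c_j)$, we write $\langle c_j\rangle$ for the partition, of the size required by the context, whose parts are those $c_j$ which are at least $2$, together with parts equal to $1$.
\end{defn}

Our first result proves Clozel's conjecture for the three standard operations. There is no condition on the ramification, on the Arthur $\SL_2$, or on the residue characteristic.

\begin{thm}\label{thm:main}
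Let $m\le n$ and $d=n-m$. Let $\p=[b_j]$ and $\p_2=[b'_i]$ be partitions.
\begin{enumerate}[label=(\alph*)]
\item If $\pi\in\Pi_{\p}(G_n)$, then $\supp(\pi|_{G_m})\subseteq\Pi_{\langle b_j-2d\rangle}(G_m)$.
\item If $\pi\in\Pi_{\p}(G_m)$, then $\supp(\Ind_{G_m}^{G_n}\pi)\subseteq\Pi_{\langle b_j-2d\rangle}(G_n)$, where $\Ind$ is unitary induction.
\item If $\pi\in\Pi_{\p}(G_n)$ and $\pi_2\in\Pi_{\p_2}(G_n)$, then $\supp(\pi\otimes\pi_2)\subseteq\Pi_{\langle b_j+b'_i-N\rangle}(G_n)$, where $(i,j)$ runs over all pairs.
\end{enumerate}
\end{thm}

The partitions obey the same rules as Venkatesh found for general linear groups. Our second result concerns arbitrary reductive subgroups, spherical or not.

\begin{thm}\label{thm:L2}
Let $H$ be the group of $F$-points of a reductive algebraic subgroup of $G_n$. Then there is a partition $\p$, in which at most one part has odd multiplicity, such that
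\[\supp L^2(H\backslash G_n)\subseteq\Pi_{\p}(G_n).\]
\end{thm}

Let us explain how the Ramanujan conjecture is avoided in Theorem \ref{thm:main}. Call an irreducible representation \emph{half-integral} if all exponents in its cuspidal support lie in $\frac12\Z$. The known bounds towards Ramanujan show that a member of the support differs from a representation of Arthur type by exponents of size less than $\frac12$. A local argument shows that it is half-integral, so these exponents vanish. Both halves are needed: the representations $\abs^{1/2}\rtimes\pi'$ of \cite{Lo26} are unitary and half-integral, but not of Arthur type. The proof has three steps.

\begin{enumerate}
\item The main step is the half-integrality of the support (Theorem \ref{thm:half}). If it fails, we consider the fastest growing exponents which do not come from a certain set $\Sigma$ of half-integral supercuspidal representations. Since unitary representations are Hermitian, the corresponding central characters are real. Using the Bernstein center of $\GL_k(F)$, we build a Hecke operator whose spectrum has a real spike sticking out of a disc. On the other hand, the asymptotics of matrix coefficients continue its resolvent across the spike, which is absurd. For tensor products, the last point rests on an inequality for the Jacquet modules of representations of Arthur type (Proposition \ref{prop:inequality}).
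\item For unramified representations, estimates of spherical functions produce one member of the support with the predicted partition (Proposition \ref{prop:unramified}).
\item We globalize the given representations and apply the Burger--Sarnak principle at two places, one of them unramified. The use of a second place to fix the Arthur $\SL_2$ is Clozel's idea. This proves (a) and (c), and a doubling argument reduces (b) to (a).
\end{enumerate}

For Theorem \ref{thm:L2}, we globalize the pair $(H,G_n)$ so that it is compact at infinity. The Ramanujan conjecture is known for all automorphic forms on such a group.

Like the notion of Arthur type itself, our results rest on \cite{Art13}; see \cite{AGIKMS24} for its status. We do not treat restriction or induction of a general representation of Arthur type along an arbitrary subgroup. Nor do we prove that the parameters in Theorem \ref{thm:L2} factor through the dual group of a spherical variety.

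\subsection*{Structure of the paper}
We fix notation in \S\ref{sec:prelim} and study Jacquet modules in \S\ref{sec:Jacquet}. Steps (1) and (2) are carried out in \S\ref{sec:half} and \S\ref{sec:unramified}, which are purely local. The global input is collected in \S\ref{sec:global}, and both theorems are proved in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Let $\mathcal O$ be the ring of integers of $F$, with uniformizer $\varpi$ and residue field of order $q$. Let $P_k$ be the standard parabolic subgroup of $G_n$ with Levi subgroup $\GL_k(F)\times G_{n-k}$. This also defines the embedding $G_{n-k}\subseteq G_n$. The modulus character of $P_k$ is $|\det|^{N_n-k}$. We write $r_k$ for the normalized Jacquet functor along $P_k$, and $\times$, $\rtimes$ for normalized parabolic induction. Outer tensor products are denoted by $\boxtimes$, and $\sigma\le\pi$ means that $\sigma$ is a subquotient of $\pi$. Put $x^+=\max(x,0)$.

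\subsection{General linear groups}\label{subsec:GL}
For a supercuspidal representation $\rho$ of $\GL_{d_\rho}(F)$, let $e(\rho)$ be the real number for which $\rho\abs^{-e(\rho)}$ is unitary. For unitary $\rho$, we have the square-integrable representations $\St(\rho,a)$ and the generalized Speh representations $u_\rho(a,b)$. We call $\Delta=\St(\rho,a)\abs^x$ a segment, and put $e(\Delta)=x$.

Let $Z(\rho,l)$ be the irreducible subrepresentation of $\rho\times\rho\abs\times\cdots\times\rho\abs^{l-1}$. Zelevinsky's classification \cite{Zel80} realizes an irreducible representation $\tau$ of $\GL_k(F)$ as the socle of a suitably ordered product $\bigtimes_iZ(\rho_i,l_i)$. We put $\ell(\tau)=\max_il_i$.

The cuspidal support of $\tau$ is a multi-set $c$ of supercuspidal representations. It determines the central character $\omega_c$. We put
\[\kappa(\tau)=\kappa(c)=-\sum_{\rho\in c}d_\rho\,e(\rho),\qquad\text{so that}\quad|\omega_c(\varpi)|=q^{\kappa(c)}.\]
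The Bernstein center $\FZ_k$ of $\GL_k(F)$ is the ring of regular functions on the variety of cuspidal supports. It acts on all smooth representations, compatibly with parabolic induction (\cite{BD84}). In particular, if $z\in\FZ_k$ vanishes at every $c$ containing $\rho$, then $z$ kills $\rho\times\Gamma$ for every smooth representation $\Gamma$.

A \emph{word} of a representation of $\GL_k(F)$ or $G_n$ is a sequence $(\rho_1,\dots,\rho_r)$ of supercuspidal representations of general linear groups such that, for some irreducible $\pi'$, the representation $\rho_1\boxtimes\cdots\boxtimes\rho_r\boxtimes\pi'$ occurs in one of its Jacquet modules.

\subsection{Arthur packets}
An Arthur parameter of $G_n$ is an $N$-dimensional representation
\begin{equation}\label{eq:psi}
\psi=\bigoplus_i\rho_i\otimes S_{a_i}\otimes S_{b_i}
\end{equation}
of $W_F\times\SL_2(\BC)\times\SL_2(\BC)$ with values in the dual group, where the $\rho_i$ are unitary. The $i$-th summand contributes $d_{\rho_i}a_i$ parts equal to $b_i$ to $\p(\psi)$. We say that $\psi$ has good parity if all summands are self-dual of the same type as $\psi$. For a partition $\p=[b_j]$ of $N$, let $\nu(\p)\in\R^n$ list in non-increasing order the $n$ largest of the numbers $\frac{b_j+1}2-i$ with $1\le i\le b_j$. This vector determines $\p$. We use the following facts.

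\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} (\cite[Theorem 2.2.1]{Art13}) A certain signed sum $\eta_\psi$ of the members of $\Pi_\psi$ is stable, and it transfers to the twisted character of $\bigtimes_iu_{\rho_i}(a_i,b_i)$. The same holds for even orthogonal groups, up to the outer automorphism. Let $\psi_+$ and $\psi_-$ collect the summands with $b_i$ odd and even respectively. Then the unsigned sum $\sum_{\pi\in\Pi_\psi}\pi$ is the endoscopic transfer of $\eta_{\psi_+}\boxtimes\eta_{\psi_-}$.
\item\label{A2} (\cite[Proposition 2.4.3]{Art13}) If $\psi=\psi_0\oplus(\rho\oplus\rho^\vee)\otimes S_a\otimes S_b$, then $\Pi_\psi$ consists of the irreducible summands of $u_\rho(a,b)\rtimes\pi_0$ for $\pi_0\in\Pi_{\psi_0}$.
\item\label{A3} (\cite[Proposition 6.4]{Moe09}) For an unramified representation $\sigma$ of $G_n$, let $\nu(\sigma)=(\nu_1\ge\dots\ge\nu_n\ge0)$ be the dominant real part of its Satake parameter. If $\sigma\in\Pi_{\p}(G_n)$, then $\nu(\sigma)=\nu(\p)$.
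\end{enumerate}

\subsection{Unitarity}
The unitary dual carries the Fell topology. We use the following standard facts.
\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} A unitary representation is a direct integral over its support, which is closed. Weak containment is transitive, and it is preserved by restriction and by outer tensor products. If $\sigma_j\to\sigma$, then $\|\sigma(f)\|\le\liminf\|\sigma_j(f)\|$ for every test function $f$.
\item\label{U2} (\cite{Ber74,Tad88}) Let $K$ be a compact open subgroup. As $\sigma$ runs over the irreducible unitary representations with $\sigma^K\ne0$, the dimension of $\sigma^K$ is bounded, and the cuspidal support of $\sigma$ stays in a compact set.
\item\label{U3} If $\sigma$ is an irreducible unitary representation of $G_n$, then the multi-set of segments in its Langlands data is stable under complex conjugation. Indeed, $\overline\sigma\cong\sigma^\vee$, and $\sigma^\vee$ has the same segments as $\sigma$.
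\end{enumerate}

\section{Jacquet modules of representations of Arthur type}\label{sec:Jacquet}

\subsection{An inequality for exponents}

\begin{lemma}\label{lem:shuffle}
Let $\pi\in\Pi_\psi$, with $\psi$ as in \eqref{eq:psi}. Every word of $\pi$ is a shuffle of words of the representations $u_{\rho_i}(a_i,b_i)$. In particular, $\pi$ is half-integral.
\end{lemma}

\begin{proof}
Let $D_\rho$ be the operator on virtual representations which extracts from the Jacquet module the terms $\rho\boxtimes\pi'$. Jacquet modules are compatible with ordinary and twisted endoscopic transfer (\cite{Hir04}, \cite[\S6 and Appendix C]{Xu17}). Explicitly, $D_\rho$ takes the transfer of $\eta_+\boxtimes\eta_-$ to the sum of the transfers of $D_\rho\eta_+\boxtimes\eta_-$ and $\eta_+\boxtimes D_\rho\eta_-$. Moreover, the twisted transfer, which is injective, takes $D_\rho$ to the operator extracting the terms $\rho\boxtimes\pi'\boxtimes\rho^\vee$.

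A word of $\pi$ defines a composition of operators $D_\rho$ which does not kill the unsigned sum in \ref{A1}. Hence it is a shuffle of two sequences whose operators do not kill $\eta_{\psi_+}$ and $\eta_{\psi_-}$ respectively. These are words of the corresponding products of Speh representations, and we conclude by the geometric lemma.
\end{proof}

\begin{prop}\label{prop:inequality}
Let $\pi$ be a representation of $G_n$ of Arthur type, and let $\tau\boxtimes\pi'\le r_k(\pi)$ be irreducible. Then
\[\kappa(\tau)\le\ell(\tau)\,\frac{N-k}2 .\]
\end{prop}

\begin{proof}
Put $\ell=\ell(\tau)$. The highest Bernstein--Zelevinsky derivative lowers each $l_i$ in the Zelevinsky data by one (\cite[Theorem 8.1]{Zel80}). Hence some Jacquet module of $\tau$ has a subquotient $\gamma_1\boxtimes\cdots\boxtimes\gamma_\ell$ with every $\gamma_i$ irreducible and generic. A generic irreducible representation embeds in the product of its cuspidal support arranged with non-increasing exponents (\cite[Theorem 6.1]{Zel80}). So the cuspidal support of $\tau$ can be ordered into a word of $\pi$ which is a concatenation of $\ell$ runs with non-increasing exponents.

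We apply Lemma \ref{lem:shuffle} to this word. By \cite{KL12}, a word of $u_\rho(a,b)$ lists the boxes of a Young diagram inside a rectangle with $a$ rows and $b$ columns. Each row is listed from left to right, and the box $(i,j)$ has exponent
\[\Big(\frac{a+1}2-i\Big)-\Big(\frac{b+1}2-j\Big).\]
The exponents increase strictly along a row, so every row has length $l\le\ell$. The first bracket has non-negative sum over each column. The second has sum $l(b-l)/2$ over a row of length $l$. Summing over all rows of all rectangles, including empty rows, we get
\[\kappa(\tau)\le\sum d_\rho\,\frac{l(b-l)}2\le\frac\ell2\sum d_\rho(b-l)=\frac\ell2(N-k).\qedhere\]
\end{proof}

\subsection{Tensor products for general linear groups}

\begin{lemma}\label{lem:GL}
Let $\tau_1,\tau_2$ be half-integral irreducible representations of $\GL_k(F)$ such that $\ell(\tau_1)+\ell(\tau_2)>k$. Then there is a supercuspidal $\rho_0$ with $e(\rho_0)\in\frac12\Z$ such that every $z\in\FZ_k$ vanishing at all $c\ni\rho_0$ acts nilpotently on $\tau_1\otimes\tau_2$.
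\end{lemma}

\begin{proof}
Let $\mathcal C(\rho,l)$ be the smallest class of smooth representations of $\GL_k(F)$ which is closed under subquotients and extensions and contains $Z(\rho,l)\times\Gamma$ for every smooth $\Gamma$. Consider the exact functor
\[\Phi(\tau)=C_c^\infty(F^k\smallsetminus\{0\})\otimes\tau.\]
It is restriction to the mirabolic subgroup followed by unnormalized compact induction. By \cite[\S3.5]{BZ77}, $\Phi(\tau)$ has a filtration with quotients $\tau^{(j)}\times\Gamma_j$ for $1\le j\le k$, where $\tau^{(j)}$ is the $j$-th derivative and $\Gamma_j$ is the Gelfand--Graev representation of $\GL_j(F)$. The only non-zero derivatives of $Z(\rho,l)$ are itself and $Z(\rho,l-1)$, and $Z(\rho,l)\subseteq Z(\rho,l-1)\times\rho\abs^{l-1}$. Thus the Leibniz rule (\cite[\S4]{BZ77}) shows that $\Phi$ maps $\mathcal C(\rho,l)$ into $\mathcal C(\rho,l-1)$ for $l\ge2$.

We may assume that $\ell(\tau_1)>k/2$. Put $r=k-\ell(\tau_1)$, so that $r<\ell(\tau_2)$. The longest Zelevinsky segment of $\tau_1$ must consist of characters. Hence $\tau_1\le(\chi\circ\det)\times\tau'$, where $\chi$ is a character with $e(\chi)\in\frac12\Z$ and $\tau'$ is an irreducible representation of $\GL_r(F)$. Now $\tau'$ is a quotient of $C_c^\infty(\GL_r(F))$, and
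\[(\chi\circ\det)\times C_c^\infty(\GL_r(F))\cong\chi\abs^{r/2}\otimes C_c^\infty(\{r\times k\text{ matrices of rank }r\}).\]
The set of such matrices is open in $(F^k\smallsetminus\{0\})^r$. Therefore $\tau_1\otimes\tau_2\le\chi\abs^{r/2}\otimes\Phi^r(\tau_2)$. We have $\tau_2\in\mathcal C(\rho,\ell(\tau_2))$ for some $\rho$ in its cuspidal support. It follows that $\tau_1\otimes\tau_2\in\mathcal C(\rho_0,1)$ for $\rho_0=\rho\chi\abs^{r/2}$. By \S\ref{subsec:GL}, $z$ is nilpotent on every member of this class.
\end{proof}

\subsection{The growing part of the Jacquet module}
We treat restriction and tensor products together.

\begin{notation}\label{not:setting}
With the notation of Theorem \ref{thm:main}, we are in one of the following cases.
\begin{itemize}
\item[(R)] $\mathcal G=G_n$, $\Pi=\pi\in\Pi_{\p}(G_n)$, and $\p'=\langle b_j-2d\rangle$.
\item[(T)] $m=n$, $\mathcal G=G_n\times G_n$, $\Pi=\pi\boxtimes\pi_2$, and $\p'=\langle b_j+b_i'-N\rangle$.
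\end{itemize}
We regard $G_m$ as a subgroup of $\mathcal G$, embedded diagonally in case (T). For $1\le k\le m$, let $Q_k\subseteq\mathcal G$ be $P_k$ in case (R) and $P_k\times P_k$ in case (T). Let $J_k$ be the unnormalized Jacquet module of $\Pi$ along $Q_k$, restricted to $\GL_k(F)\subseteq G_m$ and twisted by $|\det|^{-(N_m-k)/2}$.
\end{notation}

The element $t=\varpi1_k$ is central in the Levi subgroup of $Q_k$, so it satisfies a polynomial equation on $J_k$. Write $J_k=J_k^+\oplus J_k^0$, where the eigenvalues of $t$ have modulus $>1$ on $J_k^+$ and $\le1$ on $J_k^0$.

\begin{prop}\label{prop:nilpotent}
There is a finite set $\Sigma_0$ of supercuspidal representations with exponents in $\frac12\Z$ such that, for every $k$, every $z\in\FZ_k$ which vanishes at all $c$ meeting $\Sigma_0$ is nilpotent on $J_k^+$.
\end{prop}

\begin{proof}
In case (R), $J_k$ has a finite filtration whose quotients are multiples of $\tau\abs^d$, with $\tau\boxtimes\pi'\le r_k(\pi)$. We let $\Sigma_0$ be the union of their cuspidal supports.

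In case (T), the quotients are multiples of $\tau_1\otimes\tau_2\otimes\abs^{(N-k)/2}$, where $\tau_1$ and $\tau_2$ come from $r_k(\pi)$ and $r_k(\pi_2)$. Such a quotient belongs to $J_k^+$ only if $\kappa(\tau_1)+\kappa(\tau_2)>k(N-k)/2$. By Proposition \ref{prop:inequality} this forces $\ell(\tau_1)+\ell(\tau_2)>k$. We let $\Sigma_0$ consist of the representations $\rho_0\abs^{(N-k)/2}$ given by Lemma \ref{lem:GL}.
\end{proof}

\section{The support is half-integral}\label{sec:half}

This section is devoted to the following theorem.

\begin{thm}\label{thm:half}
In both cases of Notation \ref{not:setting}, every $\sigma\in\supp(\Pi|_{G_m})$ is half-integral.
\end{thm}

\subsection{A lemma on resolvents}

\begin{lemma}\label{lem:resolvent}
Let $A$ be a bounded operator on a Hilbert space, and let $R>0$. Assume the following.
\begin{enumerate}[label=(\roman*)]
\item Every point of $\Spec A$ of modulus $>R$ is real.
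\item There are $C>0$ and $D\in\Z_{>0}$ such that $\|(\zeta-A)^{-1}\|\le C\dist(\zeta,\Spec A)^{-D}$ whenever this distance lies in $(0,1]$.
\item We have $\limsup_j|\langle A^j\xi,\xi'\rangle|^{1/j}\le R$ for all $\xi,\xi'$ in a dense subspace.
\end{enumerate}
Then the spectral radius of $A$ is at most $R$.
\end{lemma}

\begin{proof}
Suppose that the spectral radius $r$ exceeds $R$. Take $\zeta_0\in\Spec A$ of modulus $r$; it is real. For $\xi,\xi'$ as in (iii), the function
\[\phi(\zeta)=\sum_{j\ge0}\zeta^{-j-1}\langle A^j\xi,\xi'\rangle\]
is holomorphic for $|\zeta|>R$. It equals $\langle(\zeta-A)^{-1}\xi,\xi'\rangle$ on the connected set $\{|\zeta|>R\}\smallsetminus[-r,r]$.

Fix $0<\epsilon<\min(1,(r-R)/2)$. On the circle $|\zeta-\zeta_0|=\epsilon$ we have
\[\dist(\zeta,\Spec A)\ge|\mathrm{Im}\,\zeta|,\qquad|(\zeta-\zeta_0)^2-\epsilon^2|=2\epsilon|\mathrm{Im}\,\zeta|.\]
By (ii) and the maximum principle,
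\[|(\zeta-\zeta_0)^2-\epsilon^2|^D\,|\phi(\zeta)|\le C(2\epsilon)^D\|\xi\|\,\|\xi'\|\qquad\text{for }|\zeta-\zeta_0|\le\epsilon.\]
By density, $\|(\zeta_0+iy-A)^{-1}\|$ stays bounded as $y\to0$. This is impossible, since this norm is at least $1/|y|$.
\end{proof}

\subsection{Extremal cuspidal supports}\label{subsec:extremal}
Fix a principal congruence subgroup $K$ of $G_m$, and let $\mathcal X$ be the set of $\sigma\in\supp(\Pi|_{G_m})$ with $\sigma^K\ne0$. We may assume that $\mathcal X$ is non-empty. Let $\Sigma$ be the smallest set of supercuspidal representations which contains $\Sigma_0$ and all self-dual ones, and which is stable under contragredients and under twisting by $\abs^{\pm1/2}$. Its members have exponents in $\frac12\Z$, and it is stable under complex conjugation.

By the Langlands classification, each $\sigma\in\mathcal X$ admits an embedding
\begin{equation}\label{eq:standard}
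\sigma\hookrightarrow\Delta_1\times\cdots\times\Delta_f\rtimes\sigma_0,\qquad e(\Delta_1)\le\dots\le e(\Delta_f)\le0,
\end{equation}
with $\sigma_0$ square-integrable. All words of $\sigma_0$ lie in $\Sigma$, by Lemma \ref{lem:shuffle}. Each $\Delta_i$ is either contained in $\Sigma$ or disjoint from it; in the second case we call it \emph{free}. Put $\kappa_\sigma=\sum_{\Delta_i\text{ free}}\kappa(\Delta_i)\ge0$. If $\kappa_\sigma=0$, then $\sigma$ is half-integral.

Let $\mathcal E_k(\sigma)$ be the set of cuspidal supports $c$, disjoint from $\Sigma$, of those $\tau$ for which $\tau\boxtimes\sigma'\le r_k(\sigma)$ for some $\sigma'$. Put
\[s_k=\sup\{\kappa(c)\mid c\in\mathcal E_k(\sigma),\ \sigma\in\mathcal X\},\qquad s=\max_{0\le k\le m}s_k.\]
Then $s_0=0$, and $s$ is finite by \ref{U2}.

For $\eta>0$, let $c_\eta(\sigma)$ be the union of the free segments with $e(\Delta_i)\le-\eta$. Free segments are not linked with the others, so these segments can be moved to the front of \eqref{eq:standard}. By Frobenius reciprocity, $c_\eta(\sigma)\in\mathcal E_j(\sigma)$ for some $j$. Letting $\eta\to0$, we get $\kappa_\sigma\le s$. Thus Theorem \ref{thm:half} will follow once we show that $s=0$.

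\begin{lemma}\label{lem:real}
Suppose that $s>0$, and let $k$ be minimal with $s_k=s$. There is $\eta\in(0,s)$ such that, for all $\sigma\in\mathcal X$, every $c\in\mathcal E_k(\sigma)$ with $\kappa(c)>s-\eta$ is stable under complex conjugation.
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $(m+1)\eta<s-s_j$ for all $j<k$. We apply Tadi\'c's formula \cite{Tad95} to \eqref{eq:standard}. It shows that $c$ is formed by taking, for each free segment $\Delta=\St(\rho,a)\abs^e$, the top $y$ entries of $\Delta$ and the top $y'$ entries of $\Delta^\vee$, where $y+y'\le a$. Hence
\[\kappa_\sigma-\kappa(c)=\sum_{\Delta\text{ free}}d_\rho\Big(|e|(a-y+y')+\frac{y(a-y)+y'(a-y')}2\Big).\]
All terms are non-negative, and the left side is less than $\eta$. So $y=a$ whenever $e\le-\eta$, which means that $c\supseteq c_\eta(\sigma)$. Thus $c_\eta(\sigma)\in\mathcal E_j(\sigma)$ with $j\le k$. Moreover,
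\[s_j\ge\kappa(c_\eta(\sigma))\ge\kappa_\sigma-m\eta\ge\kappa(c)-m\eta>s-(m+1)\eta.\]
Therefore $j=k$ and $c=c_\eta(\sigma)$. This is stable under conjugation by \ref{U3}.
\end{proof}

\subsection{Hecke operators}
We recall the relation between Hecke operators and Jacquet modules; see \cite[\S\S3--4]{Cas95} and \cite[\S3]{BD84}. Let $K'=K\cap\GL_k(F)$, and let $e_K$, $e_{K'}$ be the corresponding idempotents. Let $f$ be a compactly supported $K'$-bi-invariant function on $\GL_k(F)$ whose support consists of integral matrices. We put
\[T(f)=\int_{\GL_k(F)}f(g)\,|\det g|^{-(N_m-k)/2}\;e_K\,g\,e_K\;dg,\]
which is an element of the Hecke algebra of $(G_m,K)$.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The map $T$ is multiplicative.
\item\label{H2} Let $\sigma\in\mathcal X$, and let $K_M$ be the intersection of $K$ with the Levi subgroup of $P_k$. The natural map $\sigma^K\to r_k(\sigma)^{K_M}$ is surjective and intertwines $T(f)$ with $f$. The operator $T(te_{K'})$ is nilpotent on its kernel. Every irreducible subquotient of $r_k(\sigma)$ has non-zero $K_M$-fixed vectors.
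\item\label{H3} (Casselman's formula) Let $\xi,\xi'$ be smooth vectors of $\Pi$, and let $[\xi]$ be the image of $\xi$ in $J_k$. There are an integer $j_0$ and a linear form $\lambda$ on $J_k$, smooth for the Levi subgroup of $Q_k$, such that
\[|\det g|^{-(N_m-k)/2}\langle\Pi(g)\xi,\xi'\rangle=\lambda(g\cdot[\xi])\]
for all $g\in\GL_k(F)$ with entries in $\varpi^{j_0}\mathcal O$.
\end{enumerate}

\subsection{Proof of Theorem \ref{thm:half}}
Suppose that $s>0$, and take $k$ and $\eta$ from Lemma \ref{lem:real}. By \ref{U2}, only finitely many members of $\Sigma$ occur in words of members of $\mathcal X$. Let $\Sigma_1\subseteq\Sigma$ be a finite set, stable under conjugation, which contains these members and $\Sigma_0$.

The supercuspidal representations form a disjoint union of copies of $\BC^\times$. Choose a regular function $P$ on this variety with zero set $\Sigma_1$, and define $z\in\FZ_k$ by
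\[z(c)=\prod_{\rho\in c}P(\rho)\overline{P(\overline\rho)}.\]
Then $z(c)=0$ if and only if $c$ meets $\Sigma_1$, and $z(c)$ is real if $c$ is stable under conjugation. Put $f=ze_{K'}$. For an integer $h$ so large that $t^{h-1}f$ is supported on integral matrices, let $A$ be the operator $T(t^hf)$ on the Hilbert space of $K$-fixed vectors of $\Pi$. Let $M$ be the supremum of $|z|$ on $\bigcup_{\sigma\in\mathcal X}\mathcal E_k(\sigma)$, which is finite and positive, and put
\[R=Mq^{h(s-\eta)}.\]
We check the hypotheses of Lemma \ref{lem:resolvent} for large $h$.

By \ref{U1} and \ref{U2}, $A$ is a direct integral of the matrices $A_\sigma=T(t^hf)|_{\sigma^K}$ with $\sigma\in\mathcal X$, whose sizes and norms are bounded. An invertible matrix $B$ of size $D$ satisfies $\|B^{-1}\|\le\|B\|^{D-1}/|\det B|$. Also, $\Spec A_\sigma\subseteq\Spec A$ for all $\sigma\in\mathcal X$, by weak containment. It follows that $\Spec A$ is the closure of $\bigcup_\sigma\Spec A_\sigma$, and that (ii) holds.

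By \ref{H1} and \ref{H2}, the non-zero eigenvalues of $A_\sigma$ are exactly the numbers
\begin{equation}\label{eq:eigenvalues}
z(c)\,\omega_c(\varpi)^h,\qquad c\in\mathcal E_k(\sigma).
\end{equation}
If one of them has modulus $>R$, then $\kappa(c)>s-\eta$, so it is real by Lemma \ref{lem:real}. This gives (i).

For (iii), let $\xi,\xi'$ be $K$-fixed vectors which are smooth for $\mathcal G$. The convolution power $(t^hf)^j$ is supported on matrices with entries in $\varpi^j\mathcal O$. By \ref{H1} and \ref{H3}, we have
\[\langle A^j\xi,\xi'\rangle=\lambda(f^jt^{hj}\cdot[\xi])\qquad\text{for large }j.\]
By Proposition \ref{prop:nilpotent}, we may replace $[\xi]$ by its component $\xi^0$ in $J_k^0$. The vectors $t^{hj}\xi^0$ lie in a fixed finite-dimensional space and grow at most polynomially in $j$. Let $\|g\|$ be the largest absolute value of an entry of $g$ or $g^{-1}$; this function is submultiplicative. The Jacquet module of $\Pi$ has finite length, so its matrix coefficients are $O(\|g\|^{D_0})$ for some $D_0$ depending only on $\Pi$. Hence
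\[\limsup_j|\langle A^j\xi,\xi'\rangle|^{1/j}\le\int_{\GL_k(F)}|f(g)|\,\|g\|^{D_0}\,dg.\]
The right side does not depend on $h$, $\xi$ or $\xi'$. Since $s-\eta>0$, (iii) holds for large $h$.

Thus the spectral radius of $A$ is at most $R$ for all large $h$. However, there are $\sigma\in\mathcal X$ and $c\in\mathcal E_k(\sigma)$ with $\kappa(c)>s-\eta$, and $z(c)\ne0$. For large $h$, the eigenvalue \eqref{eq:eigenvalues} has modulus greater than $R$. This contradiction shows that $s=0$. As $K$ was arbitrary, the theorem follows. \qed

\section{The unramified case}\label{sec:unramified}

\begin{prop}\label{prop:unramified}
In both cases of Notation \ref{not:setting}, suppose that $\Pi$ is unramified. Then $\supp(\Pi|_{G_m})$ contains an unramified representation $\sigma$ with $\nu(\sigma)=\nu(\p')$.
\end{prop}

\subsection{A combinatorial lemma}
Let $\varrho^n=(\frac{N_n+1}2-i)_{1\le i\le n}$ be the half sum of the positive roots of $G_n$. Put $\nu=\nu(\p)$, $\widetilde\nu=\nu(\p_2)$ and $\nu'=\nu(\p')$, and extend these vectors by zeros. Define $\mu\in\R^m$ by $\mu_i=\nu_i-d$ in case (R), and by $\mu=\nu+\widetilde\nu-\varrho^n$ in case (T).

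\begin{lemma}\label{lem:combinatorial}\
\begin{enumerate}[label=(\alph*)]
\item We have $\mu_1+\dots+\mu_k\le\nu'_1+\dots+\nu'_k$ for all $k\le m$.
\item If $\nu'_i>0$, then $\mu_i=\nu'_i$.
\item If $\nu'_i>\nu'_{i+1}$, then $\nu_i>\nu_{i+1}$, and in case (T) also $\widetilde\nu_i>\widetilde\nu_{i+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (R) we have $\nu_i'=(\nu_i-d)^+$, and everything is clear. Consider case (T). By symmetry, we may assume that the largest part $b$ of the two partitions belongs to $\p$. Put $r=N-b$. Then $\p'=\langle b'_i-r\rangle$ and $\nu'_i=(\widetilde\nu_i-\frac r2)^+$. The case $r=0$ is trivial, so let $r>0$.

Let $F_{\p}(k)$ be twice the sum of the first $k$ entries of $\nu(\p)$. It is the maximum of $\sum l_jc_j$ over all splittings $b_j=l_j+c_j$ into non-negative integers with $\sum l_j=k$. Part (a) says that
\begin{equation}\label{eq:F}
F_{\p}(k)+F_{\p_2}(k)-k(N-k)\le F_{\p'}(k).
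\end{equation}
For both partitions we have $\sum l_jc_j\le b\sum\frac{l_jc_j}{l_j+c_j}\le\frac bNk(N-k)$. If $b\le N/2$, then $\nu'=0$ and this proves the lemma.

Let $b>N/2$. Since $b_i'\le N-r$ for all $i$ and $N\ge2r$, we have
\begin{equation}\label{eq:2r}
\sum_i\min(b'_i,r)\ge2r.
\end{equation}
In a maximizing splitting for $\p$, write $b=(k-a)+(N-k-a')$, where $a,a'\ge0$ and $a+a'=r$. The other parts contribute at most $aa'$, so
\[F_{\p}(k)-k(N-k)\le2aa'-a(N-k)-a'k.\]
For all $l,c\ge0$ we have
\[lc-ac-a'l\le(l-a)^+(c-a')^+-aa'\min\Big(1,\frac{l+c}r\Big).\]
Indeed, the left side is $(l-a)(c-a')-aa'$, so this is clear if $l\ge a$ or $c\ge a'$. Otherwise it follows from $(1-\frac la)(1-\frac c{a'})\le1-\max(\frac la,\frac c{a'})\le1-\frac{l+c}r$. We sum this inequality over a maximizing splitting $b_i'=l_i+c_i$ for $\p_2$. By \eqref{eq:2r}, the left side of \eqref{eq:F} is at most $\sum_i(l_i-a)^+(c_i-a')^+$. The non-zero terms come from splittings of the parts $b'_i-r$ of $\p'$, and $F_{\p'}$ is non-decreasing on $[0,n]$. This proves (a).

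By \eqref{eq:2r}, the number of positive entries of $\nu'$ is at most $\frac12\sum_i(b'_i-r)^+\le\frac{b-r}2$. For $i\le\frac{b-r}2$, the number $\frac{b+1}2-i$ exceeds all entries coming from the other parts of $\p$. Hence $\nu_i=\varrho^n_i-\frac r2>\nu_{i+1}$ for such $i$, which gives (b) and (c).
\end{proof}

\subsection{Proof of Proposition \ref{prop:unramified}}
Let $\varphi_\sigma$ be the zonal spherical function of an unramified representation $\sigma$. For a dominant $x\in\R^n$, let $\Xi_x$ be the positive spherical function with parameter $x$. For dominant $\lambda\in\Z^n$, the integral formula and Macdonald's formula (\cite{Mac71}) give the following.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $|\varphi_\sigma|\le\Xi_{\nu(\sigma)}$, and $\Xi_x(\varpi^\lambda)=q^{\langle x-\varrho^n,\lambda\rangle+o(|\lambda|)}$.
\item\label{S2} If $\nu(\sigma)_i>\nu(\sigma)_{i+1}$ whenever $\lambda_i>\lambda_{i+1}$, then $|\varphi_\sigma(\varpi^{j\lambda})|^{1/j}\to q^{\langle\nu(\sigma)-\varrho^n,\lambda\rangle}$ as $j\to\infty$.
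\end{enumerate}
In \ref{S2} there is a single leading exponent. Its coefficient is a positive multiple of a product of $c$-functions evaluated in the open positive chamber, so it is not zero.

Let $\varphi$ be the restriction of $\varphi_\Pi$ to $G_m$. Then $\varphi=\int\varphi_\sigma\,d\beta(\sigma)$ for a probability measure $\beta$, whose support $\mathcal Y$ consists of unramified members of $\supp(\Pi|_{G_m})$. By Theorem \ref{thm:half} and \ref{U2}, the vectors $2\nu(\sigma)$ with $\sigma\in\mathcal Y$ form a finite subset of $\Z^m$.

By \ref{S1} and Lemma \ref{lem:combinatorial}(a), we have $|\varphi|\le C_\epsilon\Xi_{\nu'+\epsilon\varrho^m}$ for every $\epsilon>0$. We now argue as in \cite{CHH88}. The characteristic function $f$ of a double coset of $G_m(\mathcal O)$ is non-negative and self-adjoint. For $\sigma\in\mathcal Y$ we therefore get
\[|\varphi_\sigma(f)|\le\lim_j\varphi(f^{2j})^{1/2j}\le\Xi_{\nu'+\epsilon\varrho^m}(f).\]
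Hence $|\varphi_\sigma|\le\Xi_{\nu'}$. Applying \ref{S2} with $\lambda=2\nu(\sigma)$, we obtain $|\nu(\sigma)|^2\le\langle\nu',\nu(\sigma)\rangle$. So $|\nu(\sigma)|\le|\nu'|$ for all $\sigma\in\mathcal Y$.

Next take $\lambda=2\nu'$. By Lemma \ref{lem:combinatorial}(c), we may apply \ref{S2} to $\pi$, and in case (T) also to $\pi_2$. This gives $|\varphi(\varpi^{j\lambda})|^{1/j}\to q^{\langle\mu-\varrho^m,\lambda\rangle}$. Since $|\varphi|\le\max_{\sigma\in\mathcal Y}\Xi_{\nu(\sigma)}$, some $\sigma\in\mathcal Y$ satisfies
\[\langle\nu(\sigma),\nu'\rangle\ge\langle\mu,\nu'\rangle=|\nu'|^2,\]
where the equality is Lemma \ref{lem:combinatorial}(b). By the Cauchy--Schwarz inequality, $\nu(\sigma)=\nu'$. \qed

\section{Automorphic representations}\label{sec:global}

For a group $\bG$ over a number field $E$, put $[\bG]=\bG(E)\backslash\bG(\BA)$. Given distinct finite places $v$ and $w$, put $\bG_{v,w}=\bG(E_v)\times\bG(E_w)$. Let $\mathcal A(\bG)$ be the support of $L^2([\bG])$ as a representation of $\bG_{v,w}$. We write $\bG_n$ for the split group $\Sp_{2n}$ or $\SO_{2n+1}$ over $E$.

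\subsection{Bounds for the automorphic dual}
Let $0\le\theta<\frac12$. Let $\Pi^\theta_{\p}(G_n)$ be the set of unitary irreducible subquotients of the representations
\begin{equation}\label{eq:complementary}
\bigtimes_iu_{\rho_i}(a_i,b_i)\abs^{x_i}\rtimes\pi_0,\qquad|x_i|\le\theta,\quad\pi_0\in\Pi_{\psi_0},
\end{equation}
where $\psi_0$ has good parity and $\psi_0\oplus\bigoplus_i(\rho_i\oplus\rho_i^\vee)\otimes S_{a_i}\otimes S_{b_i}$ has partition $\p$. By \ref{A2}, we have $\Pi^0_{\p}=\Pi_{\p}$.

\begin{lemma}\label{lem:closed}
The set $\Pi_{\p}^\theta(G_n)$ is closed. Its half-integral members lie in $\Pi_{\p}(G_n)$.
\end{lemma}

\begin{proof}
Half-integrality forces all $x_i$ to vanish, which gives the second assertion. For the first, let $\sigma_j\to\sigma$, where $\sigma_j\le I_j$ and $I_j$ has the form \eqref{eq:complementary}. Choose $K$ with $\sigma^K\ne0$. Then $\sigma_j^K\ne0$ for large $j$. By \ref{U2} and Lemma \ref{lem:shuffle}, there are only finitely many possibilities for $\pi_0$, for the $(a_i,b_i)$, and for the inertial classes of the $\rho_i$. After passing to a subsequence, the inducing data converge to those of a representation $I$ of the same form.

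Suppose that $\sigma\not\le I$. Then some $K$-bi-invariant test function $f$ acts as the identity on $\sigma^K$ and kills all irreducible subquotients of $I$. So $I(f^**f)$ is nilpotent, and the spectral radius of $I_j(f^**f)$ tends to $0$. This spectral radius bounds $\|\sigma_j(f)\|^2$, which contradicts \ref{U1}.
\end{proof}

We need the following known case of the Ramanujan conjecture.

\begin{thm}[{\cite{HT01,Car12}, \cite[Theorem 2.1.1]{BLGGT14}}]\label{thm:Ramanujan}
Let $\dot\tau$ be a unitary cuspidal automorphic representation of a general linear group. Suppose that it is self-dual over a totally real field or conjugate self-dual over a CM field, and that $\dot\tau$ or $\dot\tau\abs^{1/2}$ is regular algebraic. Then $\dot\tau$ is tempered at all finite places.
\end{thm}

\begin{prop}\label{prop:automorphic}\
\begin{enumerate}[label=(\alph*)]
\item There is $\theta<\frac12$ such that $\mathcal A(\bG_n)\subseteq\bigcup_{\p}\Pi^\theta_{\p}(\bG_n(E_v))\times\Pi^\theta_{\p}(\bG_n(E_w))$.
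\item Let $E$ be totally real. Let $\bG$ be a form of $\bG_n$ which is compact at all real places and split at all finite places. Then $\mathcal A(\bG)\subseteq\bigcup_{\p}\Pi_{\p}(\bG(E_v))\times\Pi_{\p}(\bG(E_w))$, where $\p$ runs over the partitions in which at most one part has odd multiplicity.
\end{enumerate}
\end{prop}

\begin{proof}
The right sides are closed by Lemma \ref{lem:closed}. So it suffices to consider the representations in the spectral decomposition of $L^2$.

In (a), these are unitarily induced from discrete automorphic representations of Levi subgroups. By \cite{MW89} and \cite[Theorem 1.5.2]{Art13}, each has a global parameter $\Psi=\boxplus_i\,\dot\tau_i\boxtimes S_{b_i}$ with $\dot\tau_i$ unitary cuspidal. Its local components are subquotients of representations \eqref{eq:complementary}, where $\p$ is the partition of $\Psi$ at every place and the $x_i$ are Langlands exponents of local components of the $\dot\tau_i$. These have absolute value at most $\theta=\frac12-\frac1{N^2+1}$, by \cite{LRS99} and \cite[Proposition 3.3]{MS04}.

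In (b), Ta\"ibi \cite[Theorem 4.0.1]{Tai19} attaches to each automorphic representation $\dot\pi$ of $\bG$ a parameter $\Psi$ with self-dual $\dot\tau_i$. The finite components of $\dot\pi$ lie in the local packets of $\Psi$, and the infinitesimal characters of $\dot\pi$ and $\Psi$ agree. At each real place, the infinitesimal character consists of $N$ distinct numbers in $\frac{N+1}2+\Z$. So Theorem \ref{thm:Ramanujan} applies to every $\dot\tau_i$, and $\Psi_v$, $\Psi_w$ are Arthur parameters. Finally, each $\dot\tau_i$ of odd degree contributes $0$ (if $N$ is odd) or $\frac12$ (if $N$ is even) to the infinitesimal character. Hence there is at most one such $i$.
\end{proof}

\subsection{Globalization}

\begin{prop}\label{prop:globalize}
Let $\pi\in\Pi_{\p}(G_n)$. There are a number field $E$, places $v,w$ with $E_v\cong F$, and an unramified $\pi_w\in\Pi_{\p}(\bG_n(E_w))$ such that $\pi\boxtimes\pi_w\in\mathcal A(\bG_n)$. The same $E,v,w$ can be used for finitely many given $\pi$.
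\end{prop}

\begin{proof}
Choose a totally real field $E_0\ne\Q$ with a place $v$ of completion $F$. Let $E_1$ be its compositum with an imaginary quadratic field in which the residue characteristic splits. We also write $v$ for a place above $v$ in each extension below. Let $\delta$ be a unitary square-integrable representation of $\GL_k(F)$. We use two known globalization results.
\begin{itemize}
\item By \cite[Corollary VI.2.6]{HT01}, an unramified twist of $\delta$ is the component at $v$ of a regular algebraic conjugate self-dual cuspidal representation over $E_1$.
\item If $\delta$ is self-dual, then it is the component at $v$ of a self-dual cuspidal representation over $E_0$ which is regular algebraic up to a twist by $\abs^{1/2}$. This is \cite[Lemma 6.2.2, Corollary 6.2.4]{Art13}, applied after a quadratic twist to the quasi-split group for which $\delta$ is a simple parameter; see also \cite[Theorem 5.8]{Shi12}. If that group is trivial or a torus, one extends a character.
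\end{itemize}
In both cases Theorem \ref{thm:Ramanujan} applies. Quadratic base change \cite{AC89} in which $v$ splits preserves cuspidality, since $\delta$ is square-integrable. It also preserves temperedness. So $\delta$ is the component at $v$ of a unitary cuspidal representation over $E_1$ which is tempered at all finite places, and which is self-dual if $\delta$ is. In the self-dual case it has the same sign as $\delta$, by \cite[Theorem 1.4.2]{Art13}.

By \ref{A2}, $\pi$ is a summand of $\bigtimes_ju_{\rho_j}(a_j,b_j)\rtimes\pi_0$, where $\pi_0\in\Pi_{\psi_0}$ and $\psi_0=\bigoplus_i\rho_i\otimes S_{a_i}\otimes S_{b_i}$ has good parity. Let $\dot\tau_j$ and $\dot\tau_i$ globalize $\St(\rho_j,a_j)$ and $\St(\rho_i,a_i)$ over $E_1$. We twist the $\dot\tau_i$ by quadratic characters which are trivial at $v$, so that they become pairwise non-isomorphic. In the symplectic case, we then twist all of them by the determinant of $\Psi=\boxplus_i\,\dot\tau_i\boxtimes S_{b_i}$. This character is trivial at $v$, and the new determinant is trivial because $\Psi$ has odd degree.

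Choose a finite set $V$ of places of $E_1$ containing $v$, the archimedean places and the ramified places of the $\dot\tau_i$, such that any two $\dot\tau_i$ differ at some place of $V$. Let $E/E_1$ be a quadratic extension in which all places of $V$ split, and take the base change of everything to $E$. Then $\Psi$ is a discrete global parameter. If $\dot\tau_i$ and $\dot\tau_{i'}$ have opposite signs, the local root numbers of $\dot\tau_i\times\dot\tau_{i'}$ are $\pm1$. They are equal in pairs above $V$, and are $1$ elsewhere. Thus all symplectic root numbers are $1$, and Arthur's sign character $\varepsilon_\Psi$ is trivial.

Take $\pi_0$ at both places of $E$ above $v$. At every other place take a member of the packet with trivial character (\cite[Proposition 7.4.1]{Art13}), unramified where $\Psi$ is. By the multiplicity formula \cite[Theorem 1.5.2]{Art13}, we obtain a discrete automorphic representation $\dot\pi_0$. We induce $\dot\pi_0$ together with the residual representations attached to the pairs $(\dot\tau_j,b_j)$. By the theory of Eisenstein series, the result is weakly contained in $L^2([\bG_n])$. Its component at $v$ contains $\pi$. Let $\pi_w$ be the unramified summand of its component at a place $w$ where all data are unramified. For several $\pi$, we use a common $V$.
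\end{proof}

\subsection{Restriction and induction}
The next two lemmas are due to Burger--Sarnak \cite{BS91} and Burger--Li--Sarnak \cite{BLS92}; see also \cite{CU04}. We include proofs of the versions we need.

\begin{lemma}\label{lem:BS}
Let $\bH\subseteq\bG$ be split semisimple groups over $E$. The restriction to $\bH_{v,w}$ of a member of $\mathcal A(\bG)$ has support in $\mathcal A(\bH)$.
\end{lemma}

\begin{proof}
Give $[\bG]$ and $[\bH]$ volume $1$, and let $\mathsf R$ denote right translation. Let $\bG'$ be the group of adelic points away from $v$ and $w$. Choose on $\bG'$ a symmetric probability measure $\alpha$ of full support, and a probability measure $\beta$ with continuous compactly supported density. By weak approximation, the $\bG'$-invariant vectors of $L^2([\bG])$ are constant. So $\mathsf R(\alpha)^{2j}$ converges strongly to the projection onto the constants.

Let $\phi\in C_c([\bG])$ be smooth under $\bG_{v,w}$. On the vectors fixed by a given open subgroup of $\bG_{v,w}$, the operator $\mathsf R(\beta)$ turns $L^2$-convergence into pointwise convergence. Hence $\mathsf R(\beta*\alpha^{2j})\phi\to\int_{[\bG]}\phi$ pointwise and boundedly.

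Now let $f\in C_c([\bG])$ be smooth under $\bG_{v,w}$. For $g\in\bG'$, define $f_g\in L^2([\bH])$ by $f_g(y)=f(yg)$. For $h\in\bH_{v,w}$, we apply the above to $\phi=\mathsf R(h)f\cdot\overline f$ and integrate over $[\bH]$. This gives
\[\langle\mathsf R(h)f,f\rangle_{[\bG]}=\lim_j\int_{\bG'}\langle\mathsf R(h)f_g,f_g\rangle_{[\bH]}\;d(\beta*\alpha^{2j})(g).\]
All these functions of $h$ are invariant under one open subgroup, so the convergence is uniform on compact sets. Such $f$ are dense, so $L^2([\bG])|_{\bH_{v,w}}$ is weakly contained in $L^2([\bH])$.
\end{proof}

\begin{lemma}\label{lem:BLS}
Let $\bH\subseteq\bG$ be connected reductive groups over $E$ which are compact at all archimedean places. Then $\supp L^2(\bH_{v,w}\backslash\bG_{v,w})\subseteq\mathcal A(\bG)$.
\end{lemma}

\begin{proof}
Let $f_0\in C_c^\infty(\bH_{v,w}\backslash\bG_{v,w})$. Extend it to a function $f=f_0\otimes f_1\otimes f_\infty$ in $C_c(\bH(\BA)\backslash\bG(\BA))$. Here $f_1\ne0$ is fixed, and $f_\infty\ne0$ is supported in $\bH_\infty U$ for a neighborhood $U$ of $1$ in $\bG_\infty$. Put $\Theta(x)=\sum_{\gamma\in\bH(E)\backslash\bG(E)}f(\gamma x)$. For $g$ in a fixed compact subset of $\bG_{v,w}$, unfolding gives
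\[\langle\mathsf R(g)\Theta,\Theta\rangle=\int_{\bH(E)\backslash\bG(\BA)}\sum_\gamma f(\gamma xg)\overline{f(x)}\,dx.\]
Since $[\bH]$ is compact, $x$ may be taken in a compact set. Since $\bH\backslash\bG$ is affine, only finitely many $\gamma$ then contribute, and they lie in a finite set independent of $U$. They also lie in $\bH_\infty UU^{-1}\bH_\infty$. So for small $U$ only $\gamma=1$ contributes, and the integral is a positive constant times $\langle\mathsf R(g)f_0,f_0\rangle$. This proves the weak containment.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove (a) and (c), using Notation \ref{not:setting}. Let $\sigma\in\supp(\Pi|_{G_m})$. By Proposition \ref{prop:globalize}, there is an unramified $\Pi_w$ of Arthur type, with the same partitions as $\Pi$, such that $\Pi\boxtimes\Pi_w$ lies in $\mathcal A(\bG_n)$ or $\mathcal A(\bG_n\times\bG_n)$ respectively. By Proposition \ref{prop:unramified}, the support of $\Pi_w|_{\bG_m(E_w)}$ contains an unramified $\sigma_w$ with $\nu(\sigma_w)=\nu(\p')$.

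By \ref{U1} and Lemma \ref{lem:BS}, we have $\sigma\boxtimes\sigma_w\in\mathcal A(\bG_m)$. Proposition \ref{prop:automorphic}(a) gives one partition $\p''$ such that $\sigma$ and $\sigma_w$ both belong to $\Pi^\theta_{\p''}$. Both are half-integral by Theorem \ref{thm:half}, so both belong to $\Pi_{\p''}$ by Lemma \ref{lem:closed}. Finally, \ref{A3} gives $\nu(\p'')=\nu(\sigma_w)=\nu(\p')$. Hence $\sigma\in\Pi_{\p'}(G_m)$.

For (b), write the space defining $G_n$ as $W=W'\oplus W''$, where $W'$ defines $G_m$ and $W''$ is split of dimension $2d$. Let $W''_-$ be $W''$ with the opposite form, and realize $G_{n+d}$ on $W\oplus W''_-$. The diagonal of $W''\oplus W''_-$ is isotropic. Its stabilizer is a parabolic subgroup with Levi subgroup $\GL_{2d}(F)\times G_m$.

The graphs of isometries $W''\to W$ form an open subset of full measure among the isotropic subspaces of dimension $2d$. By Witt's theorem this subset is a single $G_n$-orbit, with stabilizer $G_m$. Therefore, as unitary representations,
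\[\Ind_{G_m}^{G_n}\pi\cong(\mathbf 1_{\GL_{2d}}\rtimes\pi)|_{G_n}.\]
By \ref{A2}, $\mathbf 1_{\GL_{2d}}\rtimes\pi$ is a finite sum of representations of Arthur type whose partition is $\p$ with two parts $2d$ added. Now (b) follows from (a) applied to $G_n\subseteq G_{n+d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
Passing to the identity component enlarges $L^2(H\backslash G_n)$, so we may assume that the subgroup is connected. Choose a totally real field $E_0$ of even degree with a place $v$ of completion $F$. Forms of $\bG_n$ are classified by local invariants in $\Z/2\Z$ with sum zero, together with their real forms (\cite{Kot86}). Since the degree is even, there is a form $\bG$ over $E_0$ which is compact at all real places and split at all finite places. We identify $\bG(E_{0,v})$ with $G_n$.

Let $Y$ be the geometric $\bG$-orbit of $\mathrm{Lie}\,H$ in the Grassmannian of $\mathrm{Lie}\,\bG$. It is smooth and geometrically connected. We claim that it is defined over $E_0$. The restriction to $H$ of the standard representation comes, geometrically, from a representation of the split $\Q$-form of $H$. That representation carries a non-degenerate invariant form over $\Q$ of the required symmetry, since non-degeneracy is an open condition. Homomorphisms to $\Sp_{2n}$ or $\SO_{2n+1}$ which are equivalent as representations are geometrically conjugate, and these groups have no outer automorphisms. The claim follows.

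The variety $Y$ has points over every real place. Indeed, a maximal compact subgroup of a complex reductive subgroup is Zariski dense in it, and is conjugate into the compact real form. Moreover, the $G_n$-orbit of $\mathrm{Lie}\,H$ is open in $Y(F)$. By Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB89}, there is a finite extension $E/E_0$, in which $v$ and all real places split completely, and a point of $Y(E)$ which lies in this orbit at the places above $v$. This point defines a subgroup $\bH\subseteq\bG$ over the totally real field $E$. At a place above $v$, which we again call $v$, it is conjugate to $H$.

Choose another finite place $w$. The space $L^2(\bH(E_w)\backslash\bG(E_w))$ has non-zero unramified vectors, so its support contains an unramified representation $\sigma_w$. For every $\sigma\in\supp L^2(H\backslash G_n)$, Lemma \ref{lem:BLS} gives $\sigma\boxtimes\sigma_w\in\mathcal A(\bG)$. By Proposition \ref{prop:automorphic}(b), both $\sigma$ and $\sigma_w$ belong to $\Pi_{\p}$ for some $\p$ in which at most one part has odd multiplicity. By \ref{A3}, $\nu(\p)=\nu(\sigma_w)$, so $\p$ does not depend on $\sigma$.
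\end{proof}

\begin{thebibliography}{AGIKMS24}

\bibitem[AC89]{AC89} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem[AGIKMS24]{AGIKMS24} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

\bibitem[AM25]{AM25} H. Atobe and A. M\'inguez, \emph{Unitary dual of $p$-adic split $\SO_{2n+1}$ and $\Sp_{2n}$: the good parity case (and slightly beyond)}, arXiv:2505.09991.

\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.

\bibitem[BD84]{BD84} J. Bernstein (r\'edig\'e par P. Deligne), \emph{Le ``centre'' de Bernstein}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

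\bibitem[Ber74]{Ber74} J. Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal. Appl. 8 (1974).

\bibitem[BLGGT14]{BLGGT14} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BLS92]{BLS92} M. Burger, J.-S. Li and P. Sarnak, \emph{Ramanujan duals and automorphic spectrum}, Bull. Amer. Math. Soc. 26 (1992).

\bibitem[BS91]{BS91} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).

\bibitem[BZ77]{BZ77} J. Bernstein and A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977).

\bibitem[Car12]{Car12} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem[Cas95]{Cas95} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

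\bibitem[CHH88]{CHH88} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[Clo04]{Clo04} L. Clozel, \emph{Combinatorial consequences of Arthur's conjectures and the Burger--Sarnak method}, Int. Math. Res. Not. (2004).

\bibitem[Clo07]{Clo07} L. Clozel, \emph{Spectral theory of automorphic forms}, IAS/Park City Math. Ser. 12, 2007.

\bibitem[CU04]{CU04} L. Clozel and E. Ullmo, \emph{\'Equidistribution des points de Hecke}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem[GG14]{GG14} W. T. Gan and R. Gomez, \emph{A conjecture of Sakellaridis--Venkatesh on the unitary spectrum of spherical varieties}, Progr. Math. 257, 2014.

\bibitem[GGP20]{GGP20} W. T. Gan, B. H. Gross and D. Prasad, \emph{Branching laws for classical groups: the non-tempered case}, Compos. Math. 156 (2020).

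\bibitem[Hir04]{Hir04} K. Hiraga, \emph{On functoriality of Zelevinski involutions}, Compos. Math. 140 (2004).

\bibitem[HJLLZ24]{HJLLZ24} A. Hazeltine, D. Jiang, B. Liu, C.-H. Lo and Q. Zhang, \emph{On Arthur representations and the unitary dual}, arXiv:2410.11806.

\bibitem[HT01]{HT01} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.

\bibitem[KL12]{KL12} A. Kret and E. Lapid, \emph{Jacquet modules of ladder representations}, C. R. Math. Acad. Sci. Paris 350 (2012).

\bibitem[Kot86]{Kot86} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

\bibitem[Lo26]{Lo26} C.-H. Lo, \emph{On unitary representations of $p$-adic $\Sp_{2n}$ and $\SO_{2n+1}$ of purely bad parity}, arXiv:2610.41742.

\bibitem[LR09]{LR09} E. Lapid and J. Rogawski, \emph{On a result of Venkatesh on Clozel's conjecture}, Contemp. Math. 489, 2009.

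\bibitem[LRS99]{LRS99} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, 1999.

\bibitem[Mac71]{Mac71} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Publ. Ramanujan Inst. 2, 1971.

\bibitem[MB89]{MB89} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).

\bibitem[Moe09]{Moe09} C. M{\oe}glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory 19 (2009).

\bibitem[MS04]{MS04} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, Geom. Funct. Anal. 14 (2004).

\bibitem[MW89]{MW89} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).

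\bibitem[Shi12]{Shi12} S. W. Shin, \emph{Automorphic Plancherel density theorem}, Israel J. Math. 192 (2012).

\bibitem[SV17]{SV17} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396, 2017.

\bibitem[Tad86]{Tad86} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

\bibitem[Tad88]{Tad88} M. Tadi\'c, \emph{Geometry of dual spaces of reductive groups (non-Archimedean case)}, J. Analyse Math. 51 (1988).

\bibitem[Tad95]{Tad95} M. Tadi\'c, \emph{Structure arising from induction and Jacquet modules of representations of classical $p$-adic groups}, J. Algebra 177 (1995).

\bibitem[Tai19]{Tai19} O. Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. 21 (2019).

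\bibitem[Ven05]{Ven05} A. Venkatesh, \emph{The Burger--Sarnak method and operations on the unitary dual of $\GL(n)$}, Represent. Theory 9 (2005).

\bibitem[Xu17]{Xu17} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $\Sp(N)$ and $\SO(N)$}, Manuscripta Math. 154 (2017).

\bibitem[Zel80]{Zel80} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup\'er. 13 (1980).

\end{thebibliography}

\end{document}
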